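\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\d{\delta}
\def\eps{\varepsilon}
\def\OK{\mathcal O_K}
\def\Tr{\operatorname{Tr}}
\def\dist{\operatorname{dist}}

\title{Number field digits and a positive definite kernel for the minimal distance problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct $n$ points $p_i\in[0,1]^d$ and lines $\ell_i\ni p_i$ such that $\dist(p_i,\ell_j)\ge n^{-1/s}e^{-C_d\sqrt{\log n}}$ for all $i\ne j$, where $s=d-2^{1-d}$. This improves the known constructions for every $d\ge 2$, and by a power of $n$ for $d\ge 3$. In the plane we also prove the upper bound $Cn^{-2/3}(\log n)^{2/3}$, which gives $Cn^{-7/6}(\log n)^{2/3}$ for Heilbronn's triangle problem.
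\end{abstract}

\maketitle

\section{Introduction}

The minimal distance problem was introduced by Cohen, Pohoata and Zakharov \cite{CPZ} in the plane and extended to higher dimensions by Maldague, Wang and Zakharov \cite{MWZ}. Given $d,n\ge 2$, it asks for
\[
\d_d(n)=\sup\ \min_{i\ne j}\dist(p_i,\ell_j),
\]
where the supremum is over points $p_1,\ldots,p_n\in[0,1]^d$ and lines $\ell_1,\ldots,\ell_n$ with $p_i\in\ell_i$. A family of parallel lines shows that $\d_d(n)\gtrsim_d n^{-1/(d-1)}$, and the pigeonhole principle shows that $\d_d(n)\lesssim_d n^{-1/d}$.

In the plane, the upper bound $\d_2(n)\le n^{-2/3+o(1)}$ was proved in \cite{CPZ} by a multiscale version of the high-low method. The motivation was Heilbronn's problem of finding the least $\Delta(n)$ such that any $n$ points in the unit square span a triangle of area at most $\Delta(n)$. Any such set contains $\gtrsim n$ disjoint pairs of points at distance $\lesssim n^{-1/2}$, and joining each pair by a line gives
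\begin{equation}\label{eq:heil}
\Delta(n)\lesssim n^{-1/2}\d_2([cn])
\end{equation}
for an absolute constant $c>0$ and all large $n$. Hence $\Delta(n)\le n^{-7/6+o(1)}$. From below, Logunov and Zakharov \cite{LZ} obtained the first power gain, $\d_2(n)\gtrsim n^{\gamma-1}$ for a small $\gamma>0$. Hunter, Pohoata, Verstra\"ete and Zhang \cite{HPVZ} reached $n^{-0.811}$ using sets without square differences. Pohoata \cite{P} then carried out their construction in a totally real number field and proved that $\d_2(n)\ge n^{-2/3-\eps}$ for any fixed $\eps>0$ and large $n$. This settled the planar exponent.

Much less is known in higher dimensions. Let $\gamma_d\in[0,1]$ be the infimum of those $\gamma\in[0,d)$ for which $\d_d(n)\ge n^{-1/(d-\gamma)}$ holds for infinitely many $n$. The results above say that $\gamma_2=1/2$, and stacking translates of a configuration gives $\gamma_d\le 1/2$ for all $d$. For large $d$ it is shown in \cite{HPVZ} that $\gamma_d=O(1/\log d)$. In the other direction, \cite{MWZ} proves that $\gamma_3>0$ and tentatively proposes $\gamma_d\ge 1/d$ as the limit to which analytic methods might be pushed.

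In this note we show that $\gamma_d$ is in fact exponentially small in $d$.

\begin{theorem}\label{thm:lower}
Let $d\ge 2$ and $s=d-2^{1-d}$. There is a constant $C_d$ such that for every $n\ge 2$,
\[
\d_d(n)\ge n^{-1/s}\exp\big(-C_d\sqrt{\log n}\big).
\]
In particular, $\gamma_d\le 2^{1-d}$.
\end{theorem}

So the inequality $\gamma_d\ge 1/d$ fails for every $d\ge 3$. In $\R^3$ the lower bound for $\d_3(n)$ rises from $n^{-2/5-o(1)}$ to $n^{-4/11-o(1)}$. In the plane, the loss $n^{\eps}$ in \cite{P} becomes $\exp(C\sqrt{\log n})$. Our second result sharpens the planar upper bound as well.

\begin{theorem}\label{thm:upper}
There is a constant $C$ such that $\d_2(n)\le Cn^{-2/3}(\log n)^{2/3}$ for every $n\ge 2$.
\end{theorem}

Together with \eqref{eq:heil}, the two theorems give
\[
e^{-C\sqrt{\log n}}\le n^{2/3}\d_2(n)\le C(\log n)^{2/3}
\qquad\text{and}\qquad
\Delta(n)\lesssim n^{-7/6}(\log n)^{2/3}.
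\]
The construction can also be reduced modulo a prime.

\begin{theorem}\label{thm:prime}
Let $d\ge2$ and $\eps>0$. For every sufficiently large prime $p$ there are $n\ge p^{d-2^{1-d}-\eps}$ points $p_i$ and lines $\ell_i$ in $\F_p^d$ such that $p_i\in\ell_j$ if and only if $i=j$.
\end{theorem}

For $d=2$ this was proved in \cite{P} for a set of primes of positive density, and for large $d$ the exponent $d-O(1/\log d)$ was obtained in \cite{HPVZ}.

Two questions remain open. We do not determine the order of magnitude of $\d_2(n)$, and in particular we cannot decide whether $\d_2(n)=o(n^{-2/3})$. For $d\ge3$ we prove no new upper bound, so we do not know whether $\gamma_d=2^{1-d}$.

The proofs are in the next section. Theorem \ref{thm:lower} builds on \cite{HPVZ} and \cite{P}. From the first we take the use of tangent lines to parabolas. From the second we take the positivity of the trace form and the use of the norm to turn nonvanishing into separation. For $d=2$ our configuration is essentially Pohoata's, except that the degree of the field grows with $n$. This is like the dimension in Behrend's construction \cite{B}, and we control the discriminant by a class field tower, as in the recent work on unit distances \cite{A}. The new idea is for $d\ge 3$. The slopes of a line are the digits of the first coordinate of its point, in a mixed base. The trace identity for one digit does not exclude an incidence, but it confines the offending point to a smaller range. This allows the next digit to be twice as long.

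The proof of Theorem \ref{thm:upper} is independent of \cite{CPZ} and involves no induction on scales. It is a linear programming bound in the manner of Delsarte and of Cohn and Elkies \cite{CE}. The positivity behind it is a regularized form of the operator inequality $|P|^{1/2}|Q|^{1/2}+|Q|^{1/2}|P|^{1/2}\ge0$ for momentum and position on the line. The latter is an endpoint case of a theorem of Chen and Siedentop \cite{CS}, which generalizes an inequality of Lieb. We prove the form that we need directly.

\section{Proofs}

Put $m=d-1$ and $s=d-2^{1-d}$. We use coordinates like those of \cite{CPZ,LZ}, but over any commutative ring. A triple $\omega=(x,y,\theta)$, where $x$ is a scalar and $y,\theta$ are vectors with $m$ entries, stands for the point $(x,y)$ together with the line $\{(x+t,y+t\theta)\}_t$. Set
\[
D(\omega,\omega')=y-y'-\theta'(x-x'),
\]
and write $D_1,\ldots,D_m$ for the entries of this vector. It vanishes exactly when the point of $\omega$ lies on the line of $\omega'$. Over $\R$, if $\theta'\in[-1,1]^m$, then the distance from this point to this line is between $|D|/\sqrt d$ and $|D|$.

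Let $K$ be a totally real number field of degree $k$, with ring of integers $\OK$ and embeddings $\sigma_1,\ldots,\sigma_k:K\to\R$. Its root discriminant is $R=|\operatorname{disc}K|^{1/k}$. For $a\in K$ write
\[
\|a\|_\infty=\max_i|\sigma_i(a)|,\qquad \|a\|^2=\frac1k\Tr(a^2)=\frac1k\sum_i\sigma_i(a)^2 .
\]

The theorems will be deduced from the two lemmas below.

\begin{lemma}\label{lem:digits}
Let $K,k,R$ be as above, let $A\ge2$ be an integer and let $N=A^{2^m}$. There is a set $X\subset\OK\times\OK^m\times\OK^m$ with the following properties.
\begin{enumerate}
\item[(i)] $|X|\ge (2R^2)^{-mk}(5k)^{-m}N^{sk-2m}$.
\item[(ii)] Every entry $a$ of every triple in $X$ satisfies $\|a\|_\infty\le N$.
\item[(iii)] For any distinct $\omega,\omega'\in X$ there is $j$ such that $0<\|D_j(\omega,\omega')\|\le 3N$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:pos}
Let $d=2$. For every $\eps\in(0,1]$ there is a function $\phi:\R\setminus\{0\}\to(0,\infty)$ with the following properties, where the implied constants are absolute.
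\begin{enumerate}
\item[(i)] $\phi(u)\gtrsim1$ for $|u|\le16$, and $\phi(u)\lesssim\eps^{-1/2}\big(1+\big|\log|u|\big|\big)$ for all $u$.
\item[(ii)] For every real-valued $f\in C_c^\infty(\R^3)$ and $0<|\lambda|\le 1/(4\eps)$, the integral
\[
S(\lambda)=\iint f(\omega)f(\omega')\,\phi\big((x-x')(\theta-\theta')\big)\cos\big(2\pi\lambda D(\omega,\omega')\big)\,d\omega\,d\omega'
\]
is nonnegative.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Since $\d_d(n)\ge 1/n$, we may assume that $n$ is large in terms of $d$. By the theorem of Golod and Shafarevich \cite{GS} (see also \cite{R}), some real quadratic field has an infinite Hilbert $2$-class field tower. An infinite pro-$2$ group has open subgroups of every index $2^j$, and an extension unramified at all places preserves both total reality and the root discriminant. So there is an absolute constant $R$ such that for every $k\in\{2,4,8,\ldots\}$ there is a totally real field of degree $k$ and root discriminant $R$. Take such a field $K$ with $\sqrt{\log n}\le k<2\sqrt{\log n}$.

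Let $A\ge2$ be the least integer for which the bound in Lemma \ref{lem:digits}(i) is at least $n$, and let $X$ be the resulting set. Either $A=2$, or the bound is less than $n$ for $A-1\ge A/2$. In both cases
\[
(sk-2m)\log N\le\log n+O_d(k).
\]
It follows that $\log N=O_d(\sqrt{\log n})$ and
\begin{equation}\label{eq:param}
(k+1)\log(3N)\le \frac1s\log n+O_d\big(\sqrt{\log n}\big).
\end{equation}

Send each $(x,y,\theta)\in X$ to the real triple $(\sigma_1(x)/N,\ \sigma_1(y)/N^2,\ \sigma_1(\theta)/N)$. Its entries lie in $[-1,1]$ by (ii), and $D$ is sent to $\sigma_1(D)/N^2$. For distinct $\omega,\omega'\in X$, let $a=D_j(\omega,\omega')$ be the entry given by (iii). It is a nonzero algebraic integer, so its norm has absolute value at least $1$. By the AM--GM inequality,
\[
1\le|\sigma_1(a)|\prod_{i=2}^k|\sigma_i(a)|\le|\sigma_1(a)|\Big(\frac{k(3N)^2}{k-1}\Big)^{(k-1)/2}\le 2(3N)^{k-1}|\sigma_1(a)|.
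\]
After shrinking $[-1,1]^d$ onto $[0,1]^d$, we have at least $n$ point-line pairs in which the distance from any point to any other line is at least
\[
\frac{(3N)^{1-k}}{4\sqrt d\,N^2}\ge \frac{(3N)^{-k-1}}{\sqrt d}.
\]
Now \eqref{eq:param} gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prime}]
Fix $k=2^u$ with $u\ge1$ and $2m/k<\eps$. The first $u+1$ primes generate a subgroup of order $2k$ in $\mathbb Q^\times/(\mathbb Q^\times)^2$. For large $p$ the Legendre symbol modulo $p$ is a character of this group, so it is trivial on a subgroup of order $k$. The square roots of the elements of this subgroup generate a totally real field $K$ of degree $k$ in which $p$ splits completely. Only finitely many fields arise in this way, so $R=O_k(1)$.

Apply Lemma \ref{lem:digits} with the largest $A$ such that $(3N)^k<p$. Then $|X|\gtrsim_{d,k}p^{s-2m/k}$. Reduce $X$ modulo a prime ideal $\mathfrak p$ with $\OK/\mathfrak p=\F_p$. By the AM--GM inequality, the entry $D_j$ in (iii) has nonzero norm of absolute value at most $(3N)^k<p$. Hence $D_j\notin\mathfrak p$, and no point lies on the line of another triple.
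\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Consider $n$ point-line pairs in the unit square with $\dist(p_i,\ell_j)\ge\d$ for $i\ne j$, where $0<\d\le1/2$. It is enough to show that
\begin{equation}\label{eq:goal}
n\lesssim\d^{-3/2}\log(1/\d),
\end{equation}
because the theorem is trivial for $\d<1/n$, and otherwise $\log(1/\d)\le\log n$. After exchanging the coordinates if necessary and discarding at most half of the pairs, we may assume that all slopes lie in $[-1,1]$. Thus we have triples $\omega_1,\ldots,\omega_n\in[-1,1]^3$ with $|D(\omega_i,\omega_j)|\ge\d$ for $i\ne j$.

Put $\rho=\d/100$. Let $f_i\le\rho^{-3}$ be a smooth probability density supported in $\omega_i+[-\rho,\rho]^3$, and let $f=\sum_if_i$. Moving the six arguments of $D$ by at most $\rho$ each inside $[-2,2]$ changes it by at most $10\rho$. So $|D|\ge\d/2$ on $\operatorname{supp}f_i\times\operatorname{supp}f_j$ for $i\neq j$.

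We use the function
\[
\psi(u)=\frac{\sin^2\pi u}{\pi^2u^2(1-u^2)}=\int_{-1}^1w(\lambda)\cos(2\pi\lambda u)\,d\lambda,
\qquad w(\lambda)=1-|\lambda|+\frac{\sin2\pi|\lambda|}{2\pi},
\]
familiar from \cite{CE}. Here $w\ge0$ on $[-1,1]$ and $w\ge1/2$ on $[-1/2,1/2]$. Moreover $\psi\le\psi(0)=1$ everywhere, and $\psi(u)\le0$ for $|u|\ge1$. Take $\phi$ from Lemma \ref{lem:pos} with $\eps=\d/8$, and consider
\begin{align*}
I&=\iint f(\omega)f(\omega')\,\phi\big((x-x')(\theta-\theta')\big)\,\psi\big(2D(\omega,\omega')/\d\big)\,d\omega\,d\omega'\\
&=\frac\d2\int_{-2/\d}^{2/\d}w(\d\lambda/2)S(\lambda)\,d\lambda .
\end{align*}

By Lemma \ref{lem:pos}(ii), the last integrand is nonnegative. On $\operatorname{supp}f\times\operatorname{supp}f$ we have $|D|\le12$ and $|(x-x')(\theta-\theta')|\le16$. So for $|\lambda|\le1/100$ the cosine in $S(\lambda)$ is at least $1/2$, and $S(\lambda)\gtrsim n^2$. Therefore $I\gtrsim\d n^2$.

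On the other hand, expand $f(\omega)f(\omega')=\sum_{i,j}f_i(\omega)f_j(\omega')$ in the first expression for $I$. The terms with $i\ne j$ are nonpositive, since $\phi>0$ and $\psi\le0$ on their supports. If $\omega,\omega'$ are independent with density $f_i$, then each of $x-x'$ and $\theta-\theta'$ has density $O(1/\rho)$ and lies in $[-2\rho,2\rho]$. By Lemma \ref{lem:pos}(i), each term with $i=j$ is thus at most a constant times $\d^{-1/2}\log(1/\d)$. We conclude that $\d n^2\lesssim n\d^{-1/2}\log(1/\d)$, which is \eqref{eq:goal}.
\end{proof}

It remains to prove the lemmas. We start with the construction.

\begin{proof}[Proof of Lemma \ref{lem:digits}]
For $T>0$ let $\mathcal B(T)=\{a\in\OK:\|a\|_\infty<T\}$. The image of $\OK$ in $\R^k$ is a lattice of covolume $R^{k/2}\le R^k$. By averaging, some translate of $[0,T)^k$ contains at least $(T/R)^k$ lattice points. Subtracting one of them from all of them shows that $|\mathcal B(T)|\ge(T/R)^k$.

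Define the integers $B_j=A^{2^m-2^j}$ for $0\le j\le m$ and $A_j=A^{2^{j-1}}$ for $1\le j\le m$. They satisfy
\begin{equation}\label{eq:scales}
B_0=N^{1-2^{-m}},\qquad B_m=1,\qquad B_{j-1}=A_jB_j,\qquad A_jB_{j-1}=N.
\end{equation}
Let $X_0$ be the set of all triples $(x,y,\theta)$ with
\[
\theta_j\in\mathcal B(A_j/2),\quad y_j\in\mathcal B(N)\quad(1\le j\le m),\qquad x=\sum_{j=1}^mB_j\theta_j .
\]
Since $A_1\cdots A_m=B_0$, we have $|X_0|\ge(2R^2)^{-mk}(B_0N^m)^k=(2R^2)^{-mk}N^{sk}$.

For $0\le j\le m$ let $r_j=\sum_{i>j}B_i\theta_i$, so that $r_0=x$ and $r_m=0$. The numbers $B_i$ decrease by a factor of at least $2$ at each step, and hence
\begin{equation}\label{eq:tail}
\|r_j\|_\infty\le\frac12\sum_{i>j}B_{i-1}\le B_j .
\end{equation}
In particular (ii) holds for all triples in $X_0$.

Next we check that $x$ determines $\theta$. Suppose that $\sum_iB_i(\theta_i-\theta_i')=0$ and that $j$ is the last index with $\theta_j\ne\theta_j'$. Then $B_j(\theta_j-\theta_j')\in B_{j-1}\OK$. So $(\theta_j-\theta_j')/A_j$ is a nonzero algebraic integer whose conjugates all have absolute value less than $1$, which is impossible.

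For $1\le j\le m$ consider the rational integers
\[
F_j(\omega)=\Tr\Big(x^2-2\sum_{i\le j}B_iy_i\Big).
\]
On $X_0$ we have $|F_j|\le k(B_0^2+2NB_0)\le2kN^2$, so each $F_j$ takes at most $5kN^2$ values. Let $X\subset X_0$ be a largest subset on which $F_1,\ldots,F_m$ are all constant. Then (i) holds.

To prove (iii), take $\omega,\omega'\in X$. Write $t=x-x'$ and $D_i=y_i-y_i'-\theta_i't$, and let $r_j'$ be the sums $r_j$ formed from $\omega'$. We claim that for $0\le j<m$,
\begin{equation}\label{eq:claim}
D_1=\dots=D_j=0\quad\Longrightarrow\quad\|t\|\le2B_j,
\end{equation}
and that $D_1=\dots=D_m=0$ implies $t=0$. For $j=0$ this follows from \eqref{eq:tail}. If $1\le j\le m$ and $D_1=\dots=D_j=0$, then
\[
0=F_j(\omega)-F_j(\omega')=\Tr\Big(t^2+2x't-2t\sum_{i\le j}B_i\theta_i'\Big)=\Tr(t^2+2r_j't).
\]
By the Cauchy--Schwarz inequality, $\|t\|^2\le2\|r_j'\|\,\|t\|$. The claim follows from \eqref{eq:tail} and $r_m'=0$.

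If all the $D_i$ vanish, then $x=x'$, so $\theta=\theta'$ and $y=y'$. Thus for $\omega\ne\omega'$ there is a first index $j$ with $D_j\ne0$. Applying \eqref{eq:claim} to $j-1$ and using \eqref{eq:scales}, we get
\[
0<\|D_j\|\le\|y_j-y_j'\|+\|\theta_j'\|_\infty\|t\|\le2N+A_jB_{j-1}=3N.\qedhere
\]
\end{proof}

Lemma \ref{lem:pos} reduces to a statement about an explicit kernel in one variable. For $h>0$ and $\xi,\eta\in\R\setminus\{0\}$ define
\[
\kappa(\xi,\eta)=\sqrt{\frac{|\xi|}{|\xi-\eta|+h|\eta|}}+\sqrt{\frac{|\eta|}{|\xi-\eta|+h|\xi|}} .
\]

\begin{lemma}\label{lem:kernel}
For $0<h\le1/4$, the kernel $\kappa$ is bounded, continuous and positive definite on $\R\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $u=\big|\log|\xi|-\log|\eta|\big|$ and $r=e^{-u}\in(0,1]$. Then $\kappa(\xi,\eta)$ equals $\kappa_+$ if $\xi\eta>0$ and $\kappa_-$ if $\xi\eta<0$, where
\[
\kappa_\pm=(1\mp r+hr)^{-1/2}+r^{1/2}(1+h\mp r)^{-1/2}.
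\]
In particular $\kappa$ is continuous and at most $2h^{-1/2}$. We have
\[
2\kappa(\xi,\eta)=(\kappa_++\kappa_-)+\operatorname{sgn}\xi\,\operatorname{sgn}\eta\,(\kappa_+-\kappa_-),
\]
so it suffices to show that $\kappa_++\kappa_-$ and $\kappa_+-\kappa_-$, extended to even functions of $u$, are positive definite on $\R$. P\'olya's criterion \cite{Po} says that a continuous even function which is convex on $[0,\infty)$ and has a finite nonnegative limit at infinity is positive definite. Our two functions have limits $2$ and $0$, so only convexity needs to be checked.

Write $(1-v)^{-1/2}=\sum_{j\ge0}c_jv^j$, where $c_0=1$, $c_1=1/2$ and all $c_j>0$. Put
\begin{align*}
T_j&=c_j\big((1-h)^jr^j+(1+h)^{-j-1/2}r^{j+1/2}\big),\\
E&=(1+(1-h)r)^{-1/2}-(1+(1+h)r)^{-1/2}.
\end{align*}
Then $\kappa_+=\sum_jT_j$ and $\kappa_-=\sum_j(-1)^jT_j-E$, so that
\[
\kappa_++\kappa_-=2\sum_{j\text{ even}}T_j-E,\qquad
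\kappa_+-\kappa_-=2\sum_{j\text{ odd}}T_j+E .
\]
These series may be differentiated term by term. Every $T_j$ is convex in $u$, and
\[
2\,\partial_u^2T_0=\tfrac12(1+h)^{-1/2}r^{1/2}\ge r/4,\qquad 2\,\partial_u^2T_1\ge(1-h)r\ge r/4 .
\]
Finally, $\partial_u^2E=b((1-h)r)-b((1+h)r)$, where
\[
b(v)=\frac{v(v-2)}{4(1+v)^{5/2}},\qquad |b'(v)|=\frac{|v^2/2-5v+2|}{4(1+v)^{7/2}}\le\frac12\quad(v\ge0).
\]
Hence $|\partial_u^2E|\le hr\le r/4$, and both functions are convex.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pos}]
Write $e(u)=e^{2\pi iu}$. For $t>0$ let
\[
P_t(u)=\frac{2t}{t^2+4\pi^2u^2}=\int_\R e^{-t|\mu|}e(\mu u)\,d\mu,
\qquad
g(t)=\frac1{\pi\sqrt\eps}\int_0^t\frac{e^{-v/\eps}}{\sqrt{v(t-v)}}\,dv,
\]
and define $\phi(u)=\int_0^\infty P_t(u)g(t)\,dt$. Since $g$ is a convolution, its Laplace transform is a product:
\begin{equation}\label{eq:laplace}
\int_0^\infty e^{-t\mu}g(t)\,dt=\frac1{\sqrt{\mu(1+\eps\mu)}}\qquad(\mu>0).
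\end{equation}

For $t\le\eps$ the integral in the definition of $g$ is comparable to $1$. For $t>\eps$ its part over $v\le t/2$ is comparable to $\sqrt{\eps/t}$, and the rest is at most $\pi e^{-t/(2\eps)}\lesssim\sqrt{\eps/t}$. So $g(t)$ is comparable to $(t+\eps)^{-1/2}$. The range $1\le t\le2$ now gives the lower bound in (i). Splitting at $t=\eps$ gives
\[
\phi(u)\lesssim\eps^{-1/2}\log\Big(1+\frac{\eps^2}{4\pi^2u^2}\Big)+\int_\eps^\infty t^{-3/2}\,dt,
\]
which implies the upper bound in (i). In particular $S(\lambda)$ converges absolutely.

For (ii) we may assume that $\lambda>0$. Put $h=\eps\lambda\le1/4$, and let $L_\omega(z)=y+\theta(z-x)$ be the height of the line of $\omega$ above $z\in\R$. We have the identity
\[
D(\omega,\omega')+(z-x)(\theta-\theta')=L_\omega(z)-L_{\omega'}(z).
\]
For $x\ne x'$, the substitution $\mu=\lambda(z-x)/(x-x')$ in the integral for $P_t$ therefore gives
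\begin{multline*}
P_t\big((x-x')(\theta-\theta')\big)\,e\big(\lambda D(\omega,\omega')\big)\\
=\frac\lambda{|x-x'|}\int_\R\exp\Big(-\frac{t\lambda|x-z|}{|x-x'|}\Big)e\big(\lambda L_\omega(z)\big)\overline{e\big(\lambda L_{\omega'}(z)\big)}\,dz .
\end{multline*}
Integrate this against $f(\omega)f(\omega')$. Fubini's theorem applies, because the integral in $z$ of the absolute value of the right side is $2/t$. With
\[
H(x,z)=\iint f(x,y,\theta)\,e\big(\lambda(y+\theta(z-x))\big)\,dy\,d\theta,
\]
the right side becomes
\[
\iiint H(x,z)\overline{H(x',z)}\,\frac\lambda{|x-x'|}\exp\Big(-\frac{t\lambda|x-z|}{|x-x'|}\Big)\,dx\,dx'\,dz .
\]
Now integrate against $g(t)\,dt$, use \eqref{eq:laplace} and take real parts. In the variables $\xi=x-z$ and $\eta=x'-z$, with $G_z(\xi)=|\xi|^{-1/2}H(z+\xi,z)$, we obtain
\begin{equation}\label{eq:gram}
S(\lambda)=\sqrt\lambda\,\operatorname{Re}\iiint G_z(\xi)\overline{G_z(\eta)}\sqrt{\frac{|\eta|}{|\xi-\eta|+h|\xi|}}\,d\xi\,d\eta\,dz .
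\end{equation}
To justify the last exchange of integrals, note that $H(x,z)$ vanishes for $x$ outside a bounded set. Integration by parts in $\theta$ gives $|H(x,z)|\lesssim_{f,\lambda}(1+|z|)^{-1}$, and so $\|G_z\|_{L^1}\lesssim_{f,\lambda}(1+|z|)^{-1}$. The square root in \eqref{eq:gram} is bounded by Lemma \ref{lem:kernel}, so the triple integral converges absolutely.

Exchanging $\xi$ and $\eta$ in the complex conjugate of the integral in \eqref{eq:gram}, we arrive at
\[
S(\lambda)=\frac{\sqrt\lambda}2\int_\R\Big(\iint G_z(\xi)\overline{G_z(\eta)}\,\kappa(\xi,\eta)\,d\xi\,d\eta\Big)dz .
\]
By Lemma \ref{lem:kernel} the inner integral is nonnegative for every $z$, and (ii) follows.
\end{proof}

\end{document}
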